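\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Bm}{\mathbf B_-}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Pl}{\mathbb P_{\mathrm{lines}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\title{Weak Positivity of Logarithmic Cotangent Bundles via Conormal Cycles}
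\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Viehweg and Zuo asked whether the base of a smooth family of maximal variation has weakly positive logarithmic cotangent bundle. We prove this, in every dimension, when the fibers have maximal Albanese dimension. We also prove it when the fibers are of general type and have a finite \'etale cover with Albanese fibers of dimension at most one. If the fibers are of general type with globally generated cotangent bundle, weak positivity holds wherever the Kodaira--Spencer map is injective. The proofs integrate Chern classes over conormal cycles and use no Torelli theorem. The same method shows that ampleness of the cotangent bundle descends along smooth morphisms and passes, in logarithmic form, to parameter spaces of smooth subvarieties. We do not settle the question for arbitrary fibers.
\end{abstract}
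\maketitle

\section{Introduction}\label{sec:introduction}

For a family of stable curves, the sheaf $f_*\omega_{X/Y}^{\otimes2}$ plays two roles. It is a relative pluricanonical direct image, and it is the pullback of the logarithmic cotangent bundle of the moduli stack. In higher dimension these roles separate. The positivity of the first object is well understood. Viehweg proved that $f_*\omega_{X/Y}^{\otimes m}$ is weakly positive \cite{Viehweg1983}. For fibers of general type whose $m$-canonical system is free or birational, with $m\geq2$, Fu--Xiao recently read off the variation from the curvature of a fixed-point metric on this sheaf, and deduced the bigness conjectured by Green--Griffiths \cite{FuXiao2026}.

Less is known about the second object. Let $U$ carry an effectively parametrized smooth family of canonically polarized manifolds, or of good minimal models, and let $Y=U\sqcup S$ be a normal crossing compactification. Viehweg and Zuo asked whether $\omega_Y(S)$ is big, and whether $\Omega_Y^1(\log S)$ is weakly positive, perhaps even over all of $U$ \cite{Viehweg2001,ViehwegZuo2002,ViehwegZuo2003}. Campana--P\u{a}un \cite{CampanaPaun2015} and Popa--Schnell \cite{PopaSchnell2017} answered the first question. The second has a positive answer for families of curves, and by Zuo's negativity theorem \cite{Zuo2000} when a period map on $U$ is generically immersive. In general, the construction of \cite{ViehwegZuo2002} produces many logarithmic symmetric differentials, but does not control their common zeros.

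We answer the second question for several classes of fibers, with no restriction on the dimension of the fiber or of the base. Our argument maps the fibers to a variety with nef logarithmic cotangent bundle, such as the universal abelian variety, and follows the motion of their images and discriminants. It gives nothing for a general simply connected fiber, and we do not resolve the question in that case.

\subsection{The question of Viehweg and Zuo}
We work over $\mathbb C$. A \emph{smooth family} is a smooth projective surjective morphism $f:V\to U$ of smooth connected quasi-projective varieties. We write $n$ for its relative dimension and assume $d=\dim U>0$. We fix a smooth projective compactification $Y$ of $U$ whose boundary $S$ has simple normal crossings, and put
\[
 \cE=\Omega_Y^1(\log S).
\]
If the fibers are connected, $\Var(f)$ is the least transcendence degree over $\mathbb C$ of a field over which the geometric generic fiber has a birational model. The \emph{Albanese dimension} of a projective manifold is the dimension of its Albanese image.

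Let $A$ be ample on $Y$ and let $U_0\subset Y$ be open. The bundle $\cE$ is \emph{weakly positive over $U_0$} if for every $a>0$ there is $b>0$ such that $\Sym^{ab}\cE\otimes A^b$ is generated over $U_0$ by global sections. It is \emph{weakly positive} if this holds for some nonempty $U_0$. It is \emph{ample with respect to $U_0$} if $\Sym^a\cE\otimes A^{-b}$ is generated over $U_0$ for some $a,b>0$.

\begin{introtheorem}[Weak positivity]\label{thm:A}
Let $f:V\to U$ be a smooth family with connected fibers and $\Var(f)=\dim U$. Assume that a general fiber $F$ satisfies one of the following:
\begin{enumerate}
\item $F$ has Albanese dimension $n$;
\item $F$ is of general type, and some connected finite \'etale cover of $F$ has Albanese dimension at least $n-1$.
\end{enumerate}
Then $\Omega_Y^1(\log S)$ is weakly positive.
\end{introtheorem}

The fibers need not be minimal. Their Albanese images and discriminants may be singular, and the singularities may change along $U$. In case (2), the fiber itself may have no holomorphic forms. Products of families of curves show that weak positivity cannot be improved to ampleness with respect to an open set.

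The closest earlier results concern monodromy. Javanpeykar--Kr\"amer--Lehn--Maculan \cite{JKLM2025} and Kr\"amer--Maculan \cite{KraemerMaculan2025} study cohomology with rank-one coefficients for smooth varieties that embed or immerse in an abelian variety with ample normal bundle, under numerical conditions. We need none of these hypotheses.

\subsection{Weak positivity over the whole base}
When the Albanese maps are unramified, we obtain the stronger form of the question.

\begin{introtheorem}[Globally generated cotangent bundles]\label{thm:B}
Let $f:V\to U$ be a smooth family whose fibers are connected, are of general type, and have globally generated cotangent bundle. Then $\Omega_Y^1(\log S)$ is weakly positive over every open subset of $U$ at whose points the Kodaira--Spencer map is injective.
\end{introtheorem}

The mechanism is easiest to see for a smooth morphism $X\to Y$ of projective manifolds with $\Omega_X^1$ nef. Let $C\to Y$ be a curve, and let $Q$ be a quotient line bundle of $\Omega_Y^1|_C$. Pushing out the cotangent sequence gives a nef extension $W$ of $\Omega^1_{X_C/C}$ by $Q$. It has rank $n+1$ on a variety of dimension $n+1$, so
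\[
 0\leq c_{n+1}(W)=(-1)^n\chi_{\mathrm{top}}(F)\deg Q.
\]
Thus $\deg Q\geq0$ whenever $\chi_{\mathrm{top}}(F)\neq0$.

Two further steps are needed. First, inequalities on curves do not produce sections, so we replace this computation by an identity of divisor classes that controls base loci (Proposition~\ref{prop:chern}). Second, the Albanese map is ramified in general. We therefore integrate over the conormal varieties of its image and of its discriminant components. Smoothness of $f$ ensures that the motion of these subvarieties has no poles on $U$, however their singularities change.

The numerical input is the positivity theorem of Fulton--Lazarsfeld \cite{FultonLazarsfeld1983}. Its application to conormal cycles is familiar from the study of Euler characteristics \cite{FraneckiKapranov2000,LiuMaximWang2021,ArapuraMesePatel2026}. We apply it to a whole family of such cycles, in one degree higher.

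\subsection{Ample cotangent bundles}
If the target has ample cotangent bundle, the same identity yields strict positivity.

\begin{introtheorem}[Ample targets]\label{thm:C}
Let $Z$ be a projective manifold with ample cotangent bundle. Let $f:V\to U$ be a smooth family with connected fibers, and let $g:V\to Z$ be a morphism.
\begin{enumerate}
\item Suppose that $g$ is unramified on every fiber, with normal bundle $N_y$ on $V_y$. Then $\Omega_Y^1(\log S)$ is ample with respect to the open set where $T_yU\to H^0(V_y,N_y)$ is injective.
\item Suppose that $g$ is generically finite onto its image on a general fiber, and that $\Var(f)=\dim U$. Then $\Omega_Y^1(\log S)$ is weakly positive.
\end{enumerate}
\end{introtheorem}

In particular, if $X\to Y$ is a smooth surjective morphism of projective manifolds and $\Omega_X^1$ is ample, then $\Omega_Y^1$ is ample (Corollary~\ref{cor:descent}). This is a cotangent counterpart of the descent of the Fano property due to Koll\'ar--Miyaoka--Mori \cite{KMM1992}. For ascent of nefness along smooth curve fibrations, see \cite[Corollary~6.4]{Litt2016}. Theorem~\ref{thm:C} also gives Shafarevich finiteness for families of smooth subvarieties of $Z$ (Corollary~\ref{cor:finiteness}).

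Section~\ref{sec:chern} relates direct images of Chern classes to base loci. Section~\ref{sec:conormal} applies this to conormal cycles in smooth families. Section~\ref{sec:albanese} proves Theorems~\ref{thm:A} and~\ref{thm:B}, and Section~\ref{sec:ample} proves Theorem~\ref{thm:C} and its corollaries.

\section{Chern classes and base loci}\label{sec:chern}

\subsection{Restricted base loci}
Let $\xi$ be a rational divisor class on a projective manifold $P$. Its restricted base locus $\Bm(\xi)$ is the union of the stable base loci of $\xi+G$, where $G$ runs over the ample rational divisors \cite{ELMNP2006}. It depends only on the ray of the numerical class of $\xi$, and it is empty if $\xi$ is nef. The definition gives
\[
 \Bm(\xi+\xi')\subset\Bm(\xi)\cup\Bm(\xi'),\qquad
 \Bm(\mu^*\xi)\subset\mu^{-1}\Bm(\xi)
\]
for every morphism $\mu$ of projective manifolds with target $P$.

\begin{lemma}\label{lem:push}
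Let $\mu:P'\to P$ be a generically finite surjective morphism of projective manifolds. If $\mu^{-1}(q)$ is finite and disjoint from $\Bm(\xi')$, then $q\notin\Bm(\mu_*\xi')$.
\end{lemma}
\begin{proof}
Choose $G'$ ample on $P'$, and $G$ ample on $P$ with $G-\mu_*G'$ ample. For rational $\epsilon>0$, the class $\xi'+\epsilon G'$ has an effective rational representative missing the finite set $\mu^{-1}(q)$. Its direct image misses $q$. Hence $q$ is not in the stable base locus of $\mu_*\xi'+\epsilon G$.
\end{proof}

Let $\pi:\mathbb P(\cE)\to Y$ be the bundle of one-dimensional quotients of $\cE$, and let $h$ be its tautological class. A point of $\mathbb P(\cE)$ over $y\in U$ is the line spanned by a tangent vector $\nu\in T_yU$.

\begin{lemma}\label{lem:criterion}
Let $U_0\subset Y$ be open and let $t\geq0$ be rational. Suppose that $\Bm(h-t\pi^*A)$ is disjoint from $\pi^{-1}(U_0)$. If $t=0$, then $\cE$ is weakly positive over $U_0$. If $t>0$, then $\cE$ is ample with respect to $U_0$.
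\end{lemma}
\begin{proof}
This is standard, see \cite{BKKMSU2015}, and we recall the argument. For $t=0$, put $\xi=ah+\pi^*A$ with $a$ any positive integer. For $t>0$, put $\xi=ah-\pi^*A$ with an integer $a>1/t$. In both cases $\xi$ is the sum of an ample class and a positive multiple of $h-t\pi^*A$. Fix $y\in U_0$ and put $P_y=\pi^{-1}(y)$. Some multiple of $\xi$ is then $G+M$, where $G$ is ample and $|M|$ has no base point on $P_y$.

For large $j$, all sections of $jG$ on $P_y$ extend to $\mathbb P(\cE)$. The restrictions of the sections of $M$ generate an ideal containing all forms of large degree on the projective space $P_y$. Applying this $j$ times shows that all sections of $j(G+M)$ on $P_y$ extend. Thus $\Sym^{ab}\cE\otimes A^{\pm b}$ is generated at $y$ for some $b$. This property is open in $y$ and passes to multiples of $b$, so one $b$ works on all of $U_0$.
\end{proof}

\subsection{Direct images of Chern classes}
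We use two results of Fulton--Lazarsfeld \cite{FultonLazarsfeld1983}, in the form given in \cite[\S8.2]{Lazarsfeld2004}.
\begin{enumerate}
\item[(P1)] Let $\mathcal G$ be a nef $\mathbb Q$-twisted vector bundle on a projective scheme, and let $H$ be a nef divisor class. Then $H^jc_{k-j}(\mathcal G)$ has nonnegative degree on every effective $k$-cycle.
\item[(P2)] Let $\mathcal G$ be an ample vector bundle of rank $m$ on a projective variety. Every irreducible $m$-dimensional cone in $\mathcal G$ has positive intersection number with the zero section.
\end{enumerate}
The next lemma is the analogue, for Chern classes, of the nefness of Deligne pairings of nef line bundles.

\begin{lemma}\label{lem:direct-image}
Let $P$ be a connected projective manifold and $T$ a projective scheme of pure dimension $\dim P+k-1$. Let $p:T\to P$ be a morphism that is flat over a dense open set $P^\circ$; we allow $p^{-1}(P^\circ)$ to be empty. Put $c=H^jc_{k-j}(\mathcal G)$, with $H$ and $\mathcal G$ as in \textup{(P1)}. Then
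\[
 \Bm\bigl(p_*(c\cap[T])\bigr)\cap P^\circ=\emptyset.
\]
\end{lemma}
\begin{proof}
First consider a component $T_i$ that maps into $P\setminus P^\circ$. The divisor class $p_*(c\cap[T_i])$ is zero unless $p(T_i)$ is a divisor. In that case it is $[p(T_i)]$ times the degree of $c$ on a general fiber of $T_i\to p(T_i)$. This degree is nonnegative by (P1). These components therefore contribute an effective divisor disjoint from $P^\circ$.

The remaining components make up the closure of $p^{-1}(P^\circ)$. Resolve the rational map from $P$ to the Hilbert scheme of $T$. We obtain a birational morphism $\mu:P'\to P$ from a projective manifold, isomorphic over $P^\circ$, and a flat family $p':T'\to P'$ with $T'\subset T\times P'$. The contribution of the remaining components is $\mu_*\xi'$, where $\xi'=p'_*(c\cap[T'])$.

Let $C\to P'$ be a morphism from a smooth projective curve. By flatness and the compatibility of Gysin maps with direct images and Chern classes \cite[Chapter~6]{Fulton1998},
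\[
 \deg(\xi'|_C)=\int c\cap[T'\times_{P'}C].
\]
This is nonnegative by (P1). Thus $\xi'$ is nef, and Lemma~\ref{lem:push} applies.
\end{proof}

\begin{proposition}\label{prop:chern}
Let $P$ be a connected projective manifold and $\xi$ a line bundle on $P$. Let $p:\Lambda\to P$ be a surjective morphism from an integral projective variety of dimension $\dim P+m-1$. Suppose given an exact sequence of vector bundles
\[
 0\longrightarrow\cL\longrightarrow\cW\longrightarrow\cQ\longrightarrow0
\]
on $\Lambda$, with $\cL$ of rank one and $\cW$ nef of rank $m$, and a morphism $v:\cL\to p^*\xi$. Assume that $c_{m-1}(\cQ)$ has degree $\chi>0$ on a general fiber of $p$.

Let $q\in P$. If $p$ is smooth over a neighborhood of $q$, and $v$ vanishes identically on no component of $p^{-1}(q)$, then $q\notin\Bm(\xi)$.
\end{proposition}
\begin{proof}
Let $D$ be the zero divisor of $v$. Its class is $p^*\xi-c_1(\cL)$. Multiply by $c_{m-1}(\cQ)$ and use $c_1(\cL)c_{m-1}(\cQ)=c_m(\cW)$. The projection formula gives
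\begin{equation}\label{eq:identity}
 \chi\,\xi=p_*\bigl(c_{m-1}(\cQ)\cap[D]\bigr)+p_*\bigl(c_m(\cW)\cap[\Lambda]\bigr).
\end{equation}
The local equations of $D$ are nonzerodivisors on $p^{-1}(q)$. By the local criterion of flatness and properness, $D$ is flat over a neighborhood of $q$. So is $\Lambda$. The bundles $\cW$ and $\cQ$ are nef, and Lemma~\ref{lem:direct-image} applies to both terms of \eqref{eq:identity}.
\end{proof}

\section{Conormal cycles in smooth families}\label{sec:conormal}

In this section the fibers of $f:V\to U$ need not be connected.

\subsection{Nef targets and the index}
We call a smooth connected quasi-projective variety $Z$ a \emph{nef target} if it has a projective compactification $\overline Z$ with simple normal crossing boundary $\partial Z$, carrying a nef vector bundle $\cW$ and a morphism
\[
 \cW\longrightarrow\Omega^1_{\overline Z}(\log\partial Z)
\]
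that is an isomorphism over $Z$. Fix such data and put $m=\dim Z$. On the bundle $\Pl(\cW)$ of lines in $\cW$, write $\cL\subset\cW$ for the tautological line and $\cQ=\cW/\cL$. We use the same letters for their pullbacks.

Let $B\subset Z$ be a complete irreducible subvariety with $\dim B<m$. Its \emph{conormal cone} $C_B\subset\Omega_Z^1|_B$ is the closure of the conormal bundle of the smooth locus of $B$. It is irreducible of dimension $m$. The \emph{index} of $B$ is the intersection number of $C_B$ with the zero section. By \cite[Examples~4.1.2 and~4.1.8]{Fulton1998},
\begin{equation}\label{eq:index}
 \ind(B)=\int_{\Pl(C_B)}c_{m-1}(\cQ).
\end{equation}

\subsection{Displacement of conormal vectors}
Let $g:V\to Z$ be a morphism to a nef target. Choose a smooth projective compactification $X$ of $V$ such that $f$ and $g$ extend to $X\to Y$ and $X\to\overline Z$, and such that $\Delta=X\setminus V=f^{-1}(S)$ has simple normal crossings. Pullback of logarithmic forms gives
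\begin{equation}\label{eq:pullback}
 g^*\cW\longrightarrow\Omega_X^1(\log\Delta).
\end{equation}

There is an open set $Y^\circ\supset U$, with complement of codimension at least two, over which
\begin{equation}\label{eq:log-sequence}
 0\longrightarrow f^*\cE\longrightarrow\Omega_X^1(\log\Delta)
 \longrightarrow\Omega^1_{X/Y}(\log\Delta)\longrightarrow0
\end{equation}
is an exact sequence of vector bundles. Over $U$ this is the smoothness of $f$. Over a general point of $S$, all strata of $\Delta$ are smooth over $S$. A local equation of $S$ pulls back to a monomial times a unit, and its logarithmic differential has nonzero residues. The assertion follows.

\begin{lemma}\label{lem:displacement}
Let $\Gamma\subset\Pl(g^*\cW)$ be an integral closed subvariety. Suppose that its general point $(x,[\eta])$ lies over $V$, and that $\eta\circ dg_x$ vanishes on the tangent space of the fiber of $f$ through $x$. Then \eqref{eq:pullback} induces a morphism
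\[
 v:\cL\longrightarrow f^*\cE
\]
on the part of $\Gamma$ lying over $Y^\circ$. Over $U$ it is given by $v(\eta)(\nu)=\eta(dg_x(\widetilde\nu))$, where $\widetilde\nu\in T_xV$ is any lift of $\nu$.
\end{lemma}
\begin{proof}
The composite $\cL\to\Omega^1_{X/Y}(\log\Delta)$ vanishes at the general point of $\Gamma$. Its target is locally free over $Y^\circ$, so it vanishes on the whole part of $\Gamma$ over $Y^\circ$. Now use \eqref{eq:log-sequence}.
\end{proof}

An \emph{alteration} will be a generically finite surjective morphism $\tau:Y'\to Y$ from a connected projective manifold. A divisor on $Y'$ is \emph{exceptional} if its image has codimension at least two in $Y$. We write $\pi':P'=\mathbb P(\tau^*\cE)\to Y'$, and $h'$ for the pullback of $h$. If $E$ is exceptional, the direct image of $h'+\pi'^*E$ on $\mathbb P(\cE)$ is $(\deg\tau)h$.

\subsection{Unramified maps}
Suppose that $g$ is unramified on every fiber of $f$, and put $N=g^*T_Z/T_{V/U}$. For a connected component $F$ of $V_y$, the rule $\nu\mapsto dg(\widetilde\nu)$ defines a map $T_yU\to H^0(F,N|_F)$. Let $U_0$ be the open set of points $y$ at which it is injective for every component $F$.

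\begin{theorem}[Unramified maps to nef targets]\label{thm:unramified}
If $\chi_{\mathrm{top}}(V_y)\neq0$, then $\cE$ is weakly positive over $U_0$.
\end{theorem}
\begin{proof}
We may assume $U_0\neq\emptyset$, so that $n<m$. Choose a birational alteration $\tau:Y'\to Y$, isomorphic over $Y^\circ$, such that $\tau^{-1}(Y\setminus Y^\circ)$ is a divisor. The variety $\Pl(N^*)$ is smooth and projective over $U$, with fibers of dimension $m-1$. Let $\Lambda'$ be a smooth projective compactification of it that maps to $Y'$ and to $\Pl(g^*\cW)$.

Lemma~\ref{lem:displacement} gives a morphism $\cL\to\tau^*\cE$ on the part of $\Lambda'$ over $Y^\circ$. It extends to a morphism $\cL\to\tau^*\cE\otimes\cO(E)$ on $\Lambda'$, for a suitable effective exceptional divisor $E$. On $\Lambda=\Lambda'\times_{Y'}P'$, compose it with the tautological quotient. Writing $p:\Lambda\to P'$, we obtain
\begin{equation}\label{eq:v}
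 v:\cL\longrightarrow p^*\cO(h'+\pi'^*E).
\end{equation}

On $\Pl(N^*)$, the bundle $\cQ$ is an extension of $\Omega^1_{V/U}$ by $N^*/\cL$. The top Chern class of $N^*/\cL$ has degree one on the fibers of $\Pl(N^*)\to V$. Hence $c_{m-1}(\cQ)$ has degree
\[
 \chi=\int_{V_y}c_n(\Omega^1_{V_y})=(-1)^n\chi_{\mathrm{top}}(V_y)
\]
on a general fiber of $p$. This number is nonzero by hypothesis, and therefore positive by (P1).

Let $q=[\nu]$ lie over $y\in U_0$. The normal vector field defined by $\nu$ is nonzero on each component of $V_y$. Thus $v$ is nonzero on each component of $p^{-1}(q)$. Proposition~\ref{prop:chern} gives $q\notin\Bm(h'+\pi'^*E)$. Lemmas~\ref{lem:push} and~\ref{lem:criterion} complete the proof.
\end{proof}

\subsection{Critical subvarieties}
For a ramified map, several subvarieties of $Z$ move with $y$, and each detects only some tangent directions. We keep track of them through their fields of definition.

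Fix an algebraic closure $L$ of $\mathbb C(U)$, and view function fields of alterations as subfields of $L$. Let $K_0\subset L$ be a finitely generated extension of $\mathbb C$, with a model $T$. We call $K_0$ \emph{controlled} if there are an alteration $Y'$ with $K_0\subset\mathbb C(Y')$, an effective exceptional divisor $E$, and a dense open set $U'\subset Y'$ with the following properties. The set $U'$ is \'etale over $U$, the induced map $\varphi:U'\to T$ is a morphism, and
\begin{equation}\label{eq:controlled}
 [\nu]\notin\Bm(h'+\pi'^*E)
 \qquad\text{whenever }y\in U',\ \nu\in T_yU',\ d\varphi(\nu)\neq0.
\end{equation}
The choice of $T$ does not matter, since we may shrink $U'$.

\begin{lemma}\label{lem:controlled}
The compositum of finitely many controlled fields is controlled. If some controlled field has transcendence degree $d$, then $\cE$ is weakly positive.
\end{lemma}
\begin{proof}
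After shrinking $U'$, condition \eqref{eq:controlled} survives pullback to a further alteration and enlargement of $E$. We may therefore use the same $Y'$, $E$ and $U'$ for all the given fields. The compositum corresponds to the product of the maps $\varphi$, which proves the first assertion.

If the transcendence degree is $d$, then $\varphi$ is generically unramified. Choose a dense open set $U_0\subset U$ over which $\tau$ is finite, such that $\tau^{-1}(U_0)\subset U'$ and $\varphi$ is unramified on $\tau^{-1}(U_0)$. Then $\Bm(h'+\pi'^*E)$ has no point over $U_0$. Apply Lemmas~\ref{lem:push} and~\ref{lem:criterion}.
\end{proof}

Let $a:F\to Z_L$ be a morphism from a smooth projective $L$-scheme. We call an irreducible closed subvariety $R\subset F$ \emph{critical} if the rank of $da:T_F\to a^*T_{Z_L}$ at a general point of $R$ equals $\dim a(R)$. We then call $B=a(R)$ a \emph{critical image}. By generic smoothness,
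\begin{equation}\label{eq:critical}
 da(T_xF)=T_{a(x)}B\qquad\text{for general }x\in R.
\end{equation}
The \emph{field of definition} of $B$ is the residue field of the corresponding point of the Hilbert scheme of $\overline Z$, viewed as a subfield of $L$.

\begin{proposition}\label{prop:critical}
Let $g:V\to Z$ be a morphism to a nef target, and let $B$ be a critical image of $g_L:V_L\to Z_L$. If $\dim B<m$ and $\ind(B)>0$, then the field of definition of $B$ is controlled.
\end{proposition}
\begin{proof}
Write $B=g_L(R)$ with $R$ critical. Choose an alteration $\tau:Y'\to Y$ such that $R$ and $B$ are defined over $\mathbb C(Y')$, and such that $\tau^{-1}(Y\setminus Y^\circ)$ is a divisor. Over a dense open set $U'$, they spread out to flat families of integral varieties $R_y$ and $B_y$. Let $\varphi$ send $y$ to the Hilbert point of $B_y$. Then
\[
 d\varphi(\nu)\in\operatorname{Hom}(\mathcal I_{B_y},\cO_{B_y}).
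\]
Since $B_y$ is integral, a nonzero such element defines a nonzero normal vector field on every dense open subset of the smooth locus of $B_y$.

Let $\Lambda_0\subset\Pl(\cW)\times Y'$ be the closure of $\Pl(C_B)$. Let
\[
 \Gamma\subset\Pl(g^*\cW)\times_YY'
\]
be the closure of the set of pairs $(x,[\eta])$, where $x\in R$ is general and $\eta$ is conormal to $B$ at $g_L(x)$. The morphism $\Gamma\to\Lambda_0$ is proper and surjective. By \eqref{eq:critical}, Lemma~\ref{lem:displacement} applies to the image of $\Gamma$ in $\Pl(g^*\cW)$. It gives a morphism $v:\cL\to\tau^*\cE$ on the part of $\Gamma$ over $Y^\circ$.

At a general point of $\Gamma$, we can choose the lift $\widetilde\nu$ tangent to the total space of the family $R_y$. This gives
\begin{equation}\label{eq:normal-motion}
 v(\eta)(\nu)=\bigl\langle\eta,\ d\varphi(\nu)(g(x))\bigr\rangle.
\end{equation}
The right side depends only on the image point in $\Lambda_0$. Thus $v$ is the pullback of a rational map of bundles on $\Lambda_0$. That map is locally bounded over $Y^\circ$, because $\Gamma\to\Lambda_0$ is proper and surjective. It is therefore regular over $Y^\circ$ on a projective resolution $\Lambda'$ of $\Lambda_0$. As in the proof of Theorem~\ref{thm:unramified}, we obtain a morphism \eqref{eq:v} on $\Lambda'\times_{Y'}P'$, for some effective exceptional divisor $E$.

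Shrink $U'$ so that $\Lambda'$ is smooth over it, each fiber $\Lambda'_y$ is birational to $\Pl(C_{B_y})$, and \eqref{eq:normal-motion} holds on a dense subset of each fiber. The degree of $c_{m-1}(\cQ)$ on these fibers is $\ind(B)>0$, by \eqref{eq:index}. If $d\varphi(\nu)\neq0$, then \eqref{eq:normal-motion} shows that $v$ is nonzero on the irreducible fiber over $[\nu]$. Proposition~\ref{prop:chern} gives \eqref{eq:controlled}.
\end{proof}

\begin{remark}
The regularity of $v$ is needed over all of $U$, including the points at which $B_y$ becomes more singular or splits. It comes from \eqref{eq:log-sequence}, hence from the smoothness of $f$. The subsequent shrinking of $U'$ changes only the set over which we claim generation. It adds no poles to $\cE$.
\end{remark}

\subsection{Discriminants and birational models}
Let $F$ be a connected smooth projective variety over $L$, and let $a:F\to Z_L$ be a morphism. Put $B_0=a(F)$. The image of the closed set where $\operatorname{rank}da<\dim B_0$ has dimension less than $\dim B_0$. Let $B_1,\ldots,B_r$ be its irreducible components of dimension $\dim B_0-1$. We call $B_0,\ldots,B_r$ the \emph{discriminant data} of $a$.

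Each $B_j$ is a critical image. For $j=0$, take $R=F$. For $j>0$, take a component of the degeneracy locus that dominates $B_j$. The rank of $da$ at its general point is at least $\dim B_j$ and less than $\dim B_0$.

\begin{proposition}\label{prop:models}
Let $K\subset L$ be an algebraically closed subfield, containing $\mathbb C$, over which all $B_j$ are defined.
\begin{enumerate}
\item If $\dim B_0=\dim F$, then $F$ has a birational model over $K$.
\item Suppose that the components of a general fiber of $a$ are curves of genus $\gamma\geq2$. If their moduli are not constant, then $F$ has a birational model over $K$. If they have a constant modulus $\mu\in M_\gamma(L)$, then $F$ has a birational model over the algebraic closure of $K(\mu)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B^\circ$ be the complement of $B_1\cup\cdots\cup B_r$ in the smooth locus of $B_0$. It is defined over $K$. The morphism $a$ is smooth over $B^\circ\setminus\Sigma$, where $\Sigma$ is a closed $L$-subset of codimension at least two. By Zariski--Nagata purity, finite \'etale covers of $B^\circ\setminus\Sigma$ extend uniquely to $B^\circ$. In characteristic zero, extension of algebraically closed fields induces an equivalence between the categories of finite \'etale covers \cite[XIII, Proposition~4.6]{SGA1}. Hence these covers, and the morphisms between them, descend to $K$. This proves (1).

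For (2), let $M$ be the fine moduli scheme of genus $\gamma$ curves with symplectic level-three structure, and put $G=\operatorname{Sp}_{2\gamma}(\mathbb Z/3)$. Pairs consisting of a component of a fiber of $a$ and a level structure on it form a finite \'etale cover of $B^\circ\setminus\Sigma$. Let $W\to B^\circ$ be its extension, and let $\Sigma'\subset W$ be the inverse image of $\Sigma$. Both $W$ and its $G$-action are defined over $K$, and $G$ permutes the components of $W$ transitively. The classifying map
\[
 \psi:W\setminus\Sigma'\longrightarrow M_L
\]
is equivariant. The variety $F$ is birational to the quotient by $G$ of the pullback of the universal curve under $\psi$. It remains to find a field of definition of $\psi$.

If the modulus is constant, $\psi$ is locally constant and its values lie over $\mu$. It is then defined over the algebraic closure of $K(\mu)$.

Otherwise, $\psi$ is nonconstant on every component of $W$. A general complete intersection curve in such a component misses $\Sigma'$, and $\psi$ is nonconstant on it. Curves $C$ of this kind that are defined over $K$ have Zariski-dense union. By the theorem of Parshin and Arakelov \cite{Arakelov1971}, a fixed smooth curve over an algebraically closed field of characteristic zero carries only finitely many non-isotrivial smooth families of genus $\gamma$. Thus the nonconstant maps $C_L\to M_L$ form a finite set. This set is stable under $\operatorname{Aut}(L/K)$, so each of its members is defined over $K$. The graph of $\psi$ therefore has a dense set of $K$-points, and $\psi$ is defined over $K$ as a rational map.
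\end{proof}

\section{The Albanese map}\label{sec:albanese}

\subsection{The universal abelian variety}
For $e\geq1$, let $\mathcal A_e$ be the moduli scheme of principally polarized abelian varieties of dimension $e$ with symplectic level-three structure. Let $\mathcal U_e\to\mathcal A_e$ be the universal family.

\begin{lemma}\label{lem:universal}
The variety $\mathcal U_e$ is a nef target.
\end{lemma}
\begin{proof}
Faltings--Chai construct smooth toroidal compactifications $\overline{\mathcal U}_e\to\overline{\mathcal A}_e$ with normal crossing boundaries \cite[IV.5.7, IV.6.7 and VI.1.1]{FaltingsChai1990}. If $\mathbb E$ is the extended Hodge bundle, the logarithmic cotangent bundle of $\overline{\mathcal A}_e$ is $\Sym^2\mathbb E$, and the relative logarithmic cotangent bundle is the pullback of $\mathbb E$. The bundle $\mathbb E$ is nef by the semipositivity theorem for Hodge bundles with unipotent monodromy \cite{Kawamata1981}. Hence the logarithmic cotangent bundle of $\overline{\mathcal U}_e$ is an extension of nef bundles. Let $\cW$ be its pullback to a projective simple normal crossing compactification of $\mathcal U_e$ that dominates $\overline{\mathcal U}_e$.
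\end{proof}

The positivity of the index is a result of Weissauer \cite{Weissauer2011}. We include the short proof.

\begin{lemma}\label{lem:gauss}
Let $J$ be a fiber of $\mathcal U_e\to\mathcal A_e$, and let $B\subset J$ be an irreducible subvariety whose stabilizer under translations is finite. Then the conormal cone of $B$ in $J$ dominates $T_0^*J$, and $B$ has positive index in $\mathcal U_e$.
\end{lemma}
\begin{proof}
Let $C\subset J\times T_0^*J$ be the conormal cone of $B$ in $J$. The conormal cone in $\mathcal U_e$ is the inverse image of $C$ under the surjection $\Omega^1_{\mathcal U_e}|_J\to\Omega^1_J$. The two cones therefore have the same intersection number with the zero section. This number is the degree of the projection $C\to T_0^*J$.

Suppose that the image $\Sigma$ of this projection has dimension less than $e$. The cone $C$ is Lagrangian. At a general point $(x,\eta)$, the tangent space of the fiber $C_\eta\subset J$ is thus the annihilator of $T_\eta\Sigma$, which does not depend on $x$. The components of a general fiber are consequently translates of an abelian subvariety $J_\eta$ of dimension $e-\dim\Sigma>0$. There are only countably many abelian subvarieties, so one of them equals $J_\eta$ for a Zariski-dense set of $\eta$. It stabilizes $C$, and hence $B$. This is a contradiction.
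\end{proof}

\begin{lemma}\label{lem:albanese}
Let $W\to T$ be a smooth family with connected fibers of irregularity $e>0$, and let $H$ be relatively very ample. After a connected finite \'etale base change, there are a morphism $T\to\mathcal A_e$, with pulled-back abelian scheme $\mathcal J$, and a $T$-morphism $a:W\to\mathcal J$ with the following properties.
\begin{enumerate}
\item On each fiber, $a$ is an Albanese map followed by an isogeny and a translation.
\item Every endomorphism of the geometric generic fiber of $\mathcal J$ extends to $\mathcal J$.
\item Along a subvariety of $T$ over which $(W,H)$ is locally trivial, $(\mathcal J,a)$ and the map to $\mathcal A_e$ are locally constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the Albanese scheme of $W/T$. \'Etale locally on $T$, a section gives an Albanese morphism $\alpha$. Let $z_1+\cdots+z_k$ be a complete intersection of members of $|H|$ in a fiber, and put
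\[
 a(x)=k\,\alpha(x)-\sum_{i=1}^k\alpha(z_i).
\]
This depends neither on the section nor on the complete intersection, so it defines a global morphism.

After a finite \'etale base change, the kernel of a polarization of the Albanese scheme is constant. Dividing by a maximal isotropic subgroup gives a principally polarized scheme $\mathcal J$, and we compose $a$ with this isogeny. A further finite \'etale base change provides a level structure. The Galois group of $\mathbb C(T)$ acts on the endomorphisms of the geometric generic fiber through a finite group. This action is unramified over $T$, since endomorphisms act faithfully on the Tate module. After a last finite \'etale base change it is trivial, and the endomorphisms extend because $T$ is normal. All choices made are discrete, which gives (3).
\end{proof}

\subsection{Globally generated cotangent bundles}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
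We may assume $n>0$. Lemma~\ref{lem:albanese} gives a finite \'etale cover $U_1\to U$ and a morphism
\[
 g:V_1=V\times_UU_1\longrightarrow\mathcal U_e.
\]
Regard $V_1$ as a smooth family over $U$. On each component $F$ of a fiber, $g$ is an unramified map to an abelian variety $J$, because $\Omega_F^1$ is globally generated.

The stabilizer of $g(F)$ is finite. Indeed, a constant vector field tangent to $g(F)$ lies generically in the subbundle $T_F\subset g^*T_J$, and hence everywhere. It is then zero, because $F$ is of general type. By Lemma~\ref{lem:gauss}, a general one-form pulled back from $J$ has a zero on $F$. These forms generate $\Omega_F^1$, so $c_n(\Omega_F^1)>0$.

Finally, the Kodaira--Spencer map factors as
\[
 T_yU\longrightarrow H^0(F,N|_F)\longrightarrow H^1(F,T_F).
\]
Every point at which it is injective therefore lies in the set $U_0$ of Theorem~\ref{thm:unramified}. That theorem and Lemma~\ref{lem:universal} give the result.
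\end{proof}

\subsection{The Albanese discriminant}
Assume now the hypotheses of Theorem~\ref{thm:A}, and write $F_L$ for the geometric generic fiber. In case (1), put $\Pi=\pi_1(F)$. In case (2), choose a characteristic subgroup $\Pi\subset\pi_1(F)$ of finite index contained in the subgroup of the given cover. Passing to a further cover does not lower the Albanese dimension. The group $\Pi$ determines Galois covers $\widetilde F_y\to V_y$ and $\widetilde F_L\to F_L$.

\begin{proposition}\label{prop:albanese-data}
There are an abelian variety $J$ over $L$, a morphism $a:\widetilde F_L\to J$ that is an Albanese map up to isogeny and translation, and a controlled field whose algebraic closure $K$ has the following property. Both $J$ and the discriminant data of $a$ are defined over $K$.
\end{proposition}
\begin{proof}
The covers $\widetilde F_y$ need not form a family over $U$, so we first introduce a base point. The first projection $V\times_UV\to V$ has the diagonal as a section. Hence
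\[
 \pi_1(V\times_UV)=\pi_1(F)\rtimes\pi_1(V).
\]
The subgroup $\Pi\rtimes\pi_1(V)$ defines a finite \'etale cover $W\to V\times_UV$. The fiber of $W\to V$ over a point of $V_y$ is $\widetilde F_y$. Polarize this family by a high power of an $f$-ample line bundle on the second factor. It is then locally trivial along each $V_y$.

Apply Lemma~\ref{lem:albanese}. We get a finite \'etale cover $V_1\to V$, an abelian scheme $\mathcal J\to V_1$, and a morphism $W_1=W\times_VV_1\to\mathcal J$. The composite $W_1\to U$ is a smooth family. Consider a connected component of its geometric generic fiber. By part (3) of the lemma, this component has a finite \'etale cover of the form $T'\times\widetilde F_L$, on which the map to $(\mathcal U_e)_L$ is the second projection followed by a morphism
\[
 a:\widetilde F_L\longrightarrow J\subset(\mathcal U_e)_L.
\]
Here $J$ is a fiber of the universal family. The geometric generic fiber of $\mathcal J\to V_1$ is a scalar extension of $J$, so every endomorphism $u$ of $J$ extends to $\mathcal J$. It defines a morphism $g_u:W_1\to\mathcal U_e$. Every critical image of $u\circ a$ is a critical image of $(g_u)_L$: take the image of $T'\times R$.

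Let $B_0,\ldots,B_r$ be the discriminant data of $a$, and let $J_j$ be the identity component of the stabilizer of $B_j$. By Poincar\'e reducibility, there is an endomorphism $u_j$ of $J$ whose kernel has identity component $J_j$. Then $u_j^{-1}(u_j(B_j))$ is a finite union of translates of $B_j$.

The stabilizer of $u_j(B_j)$ is finite. Indeed, an abelian subvariety $J'$ that stabilizes it lies in $u_j(J)$. The identity component of $u_j^{-1}(J')$ stabilizes $B_j$, so it lies in $J_j$, and thus $J'=0$. Moreover, \eqref{eq:critical} and generic smoothness show that $u_j(B_j)$ is a critical image of $u_j\circ a$. By Lemma~\ref{lem:gauss} and Proposition~\ref{prop:critical}, applied to $g_{u_j}$, its field of definition is controlled. The same argument with $u=0$ applies to the origin of $J$, viewed as a point of $(\mathcal U_e)_L$.

The compositum of these fields is controlled by Lemma~\ref{lem:controlled}. Let $K$ be its algebraic closure. The origin of $J$ is a $K$-point, so $J$ is defined over $K$. So are its endomorphisms, since $K$ is algebraically closed. Each $B_j$ is an irreducible component of $u_j^{-1}(u_j(B_j))$, and is therefore defined over $K$.
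\end{proof}

\subsection{Albanese fibers of constant modulus}
One parameter escapes the discriminant data. If the Albanese fibers are curves of constant modulus, that modulus may still depend on $y$. Here we use the positivity of the bicanonical direct image.

\begin{lemma}\label{lem:modulus}
Suppose that the components of a general fiber of $a:\widetilde F_L\to J$ are isomorphic to a fixed curve of genus $\gamma\geq2$, with modulus $\mu\in M_\gamma(L)$. Then $\mathbb C(\mu)$ is controlled.
\end{lemma}
\begin{proof}
We first show that, near every $y_0\in U$, the modulus is realized by a smooth holomorphic family of curves. Over a small polydisc $O\ni y_0$, the covers $\widetilde F_y$ form a family $\widetilde V\to O$ with a relative Albanese map $\alpha$. The Albanese dimension of a projective manifold is the largest $k$ for which $\bigwedge^{2k}H^1\to H^{2k}$ is nonzero. It therefore equals $n-1$ on every fiber.

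Let $C_0$ be a component of a general fiber of $\alpha$ on $\widetilde F_{y_0}$. Choose functions $z_1,\ldots,z_{n-1}$ on the relative Albanese variety near $\alpha(C_0)$ that restrict to coordinates on $\alpha(\widetilde F_{y_0})$. The map
\[
 \beta=(z_1\circ\alpha,\ldots,z_{n-1}\circ\alpha,f)
\]
to $\mathbb C^{n-1}\times O$ is a submersion along $C_0$, and $C_0$ is a compact component of one of its fibers. Hence $\beta$ restricts to a smooth proper family of curves on a neighborhood of $C_0$. The kernel of $d\alpha$ is nonzero and lies in the line $\ker d\beta$, so these curves are components of Albanese fibers. For general $y$ they all have modulus $\mu(y)$, by hypothesis and continuity. Fixing the values of the $z_i$ and shrinking $O$ gives the required family $\mathcal C_O\to O$.

Now choose an alteration $\tau:Y'\to Y$ with a stable curve $c:\mathcal C\to Y'$ of generic modulus $\mu$. The bundle $\mathcal N=c_*\omega_{\mathcal C/Y'}^{\otimes2}$ is nef \cite[Theorem~4.3]{Kollar1990}. The dual Kodaira--Spencer map is a rational map
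\[
 \kappa:\mathcal N\dashrightarrow\tau^*\cE.
\]
We claim that its poles are exceptional.

If a prime divisor $D'\subset Y'$ dominates a component of $S$, then $\tau^*\cE=\Omega^1_{Y'}(\log D')$ at its generic point. There $\kappa$ is the dual logarithmic Kodaira--Spencer map of a stable curve, which is regular. Over a polydisc $O$ as above, the families $\mathcal C$ and $\tau^*\mathcal C_O$ have isomorphic general fibers. Their space of isomorphisms is finite and surjective over $\tau^{-1}(O)$. On its dominating components, $\kappa$ agrees with the pullback of the holomorphic dual Kodaira--Spencer map of $\mathcal C_O/O$. Thus $\kappa$ is locally bounded on $\tau^{-1}(O)$, hence regular. This proves the claim.

We obtain a morphism $\pi'^*\mathcal N\to\cO(h'+\pi'^*E)$ for an effective exceptional divisor $E$. Over a dense open subset of $Y'$, it is surjective at every $[\nu]$ with $d\mu(\nu)\neq0$. Let $A'$ be ample on $Y'$. For each $k>0$, the bundle $\Sym^{kb}\mathcal N\otimes A'^b$ is globally generated for large $b$. So such a point $[\nu]$ is outside the stable base locus of $k(h'+\pi'^*E)+\pi'^*A'$ for every $k$. This gives \eqref{eq:controlled}.
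\end{proof}

\subsection{Weak positivity}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $a:\widetilde F_L\to J$ and the controlled field of Proposition~\ref{prop:albanese-data}. Either $a$ is generically finite onto its image, or its general fiber is one-dimensional. In the second case $\widetilde F_L$ is of general type, so the components of that fiber have genus at least two. If their modulus is constant, adjoin it to the field. The result is controlled by Lemmas~\ref{lem:modulus} and~\ref{lem:controlled}.

In all cases we obtain a controlled field $K_0$. By Proposition~\ref{prop:models}, the variety $\widetilde F_L$ has a birational model over the algebraic closure $K$ of $K_0$. The same is true of $F_L$. In case (1), the two varieties coincide. In case (2), the birational automorphism group of $\widetilde F_L$ is the finite automorphism group of its canonical model. All its elements are thus defined over $K$, and so is the quotient by the covering group.

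It follows that
\[
 d=\Var(f)\leq\operatorname{trdeg}_{\mathbb C}K_0\leq d.
\]
Lemma~\ref{lem:controlled} shows that $\cE$ is weakly positive.
\end{proof}

\section{Ample cotangent bundles}\label{sec:ample}

\subsection{Strict positivity}
Let $Z$ be projective with $\cW=\Omega_Z^1$ ample. It is a nef target, and every proper irreducible subvariety has positive index by (P2).

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For (2), let $B_0,\ldots,B_r$ be the discriminant data of $g_L$. Each $B_j$ either equals $Z_L$, and is then defined over $\mathbb C$, or has a controlled field of definition by Proposition~\ref{prop:critical}. Proposition~\ref{prop:models}(1) shows that the compositum of these fields has transcendence degree at least $\Var(f)=d$. Apply Lemma~\ref{lem:controlled}.

For (1), assume that $U_0\neq\emptyset$, and keep the notation of the proof of Theorem~\ref{thm:unramified}. The fibers $V_y$ have ample cotangent bundle, so $\chi>0$ by (P2). Let $H$ be very ample on $Z$. Choose a small rational $\delta>0$ such that $\cW\langle-2\delta H\rangle$ is nef, and such that
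\[
 c^\delta=c_{m-1}(\cQ\langle-\delta H\rangle)
\]
has degree $\chi_\delta>0$ on a general fiber of $p$. The twisted form of \eqref{eq:identity} is
\begin{equation}\label{eq:twisted}
 \chi_\delta(h'+\pi'^*E)
 =p_*(c^\delta\cap[D])
 +p_*\bigl(c_m(\cW\langle-\delta H\rangle)\cap[\Lambda]\bigr)
 +\delta\,p_*(Hc^\delta\cap[\Lambda]).
\end{equation}
In the last term, expand
\[
 Hc^\delta=\sum_{j=0}^{m-1}\delta^jH^{j+1}c_{m-1-j}(\cQ\langle-2\delta H\rangle).
\]
Lemma~\ref{lem:direct-image} applies to each summand, and to the first two terms of \eqref{eq:twisted}. The restricted base loci of all these classes have no point over $U_0$.

We single out the summand $j=n$. A general fiber of $\Lambda'\to X$ is $\mathbb P^{m-n-1}$. On it $H$ is trivial and $c_{m-n-1}(\cQ)$ has degree one. The direct image of this summand on $\mathbb P(\cE)$ is therefore $\delta^n\pi^*\theta$, where
\[
 \theta=f_*\bigl((g^*H)^{n+1}\bigr).
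\]
Move it to the left side and apply Lemma~\ref{lem:push}. We obtain
\begin{equation}\label{eq:strict}
 \Bm\bigl(\chi_\delta h-\delta^{n+1}\pi^*\theta\bigr)\cap\pi^{-1}(U_0)=\emptyset.
\end{equation}

It remains to bound $\theta$ from below. Embed $Z$ by $|H|$. The Chow forms of the cycles $g_*[V_y]$ define a morphism $c:U\to\mathbb P^M$ \cite[Chapter~5, \S4]{GIT}. Extend it to $c':Y^\sharp\to\mathbb P^M$, where $\sigma:Y^\sharp\to Y$ is a birational alteration that is isomorphic over $U$. For a general linear space $I$ of codimension $n+1$, the class $\theta$ is represented by $f_*[g^{-1}(I)]$. This divisor has no component in $S$, and over $U$ it is cut out by evaluating the Chow form on $I$. Hence $\theta=\sigma_*c'^*\cO(1)$.

The map $c$ is quasi-finite on $U_0$. Indeed, if it were constant on a curve $C\subset U_0$, then $g(f^{-1}(C))$ would have dimension $n$. The tangent vectors of $C$ would then define zero normal vector fields. It follows that the Stein factorization of $c'$ is an isomorphism near each point of $U_0$. So $c'^*\cO(k)\otimes\sigma^*A^{-1}$ is generated over $U_0$ for large $k$, and Lemma~\ref{lem:push} gives $\Bm(k\theta-A)\cap U_0=\emptyset$. Together with \eqref{eq:strict}, this verifies the hypothesis of Lemma~\ref{lem:criterion} with $t=\delta^{n+1}/(k\chi_\delta)>0$.
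\end{proof}

\subsection{Descent and finiteness}
\begin{corollary}[Smooth descent]\label{cor:descent}
Let $f:X\to Y$ be a smooth surjective morphism of connected projective manifolds.
\begin{enumerate}
\item If $\Omega_X^1$ is ample, then $\Omega_Y^1$ is ample.
\item If $\Omega_X^1$ is nef and the fibers have nonzero Euler characteristic, then $\Omega_Y^1$ is nef.
\end{enumerate}
\end{corollary}
\begin{proof}
The Stein factorization of $f$ is \'etale over $Y$, so we may assume that the fibers are connected. Take $Z=V=X$ and $g=\mathrm{id}$. Then $N=f^*T_Y$ and $U_0=Y$. Apply Theorem~\ref{thm:C}(1) and Theorem~\ref{thm:unramified}, respectively.
\end{proof}

\begin{corollary}[Shafarevich finiteness for subvarieties]\label{cor:finiteness}
Let $Z$ be a projective manifold with ample cotangent bundle. Let $\mathcal H$ be the Hilbert scheme of its smooth connected subvarieties with a fixed Hilbert polynomial. For every smooth connected quasi-projective curve $C$, there are only finitely many nonconstant morphisms $C\to\mathcal H$.
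\end{corollary}
\begin{proof}
Let $T\subset\mathcal H$ be an irreducible closed subvariety of positive dimension, and let $U\to T$ be a projective resolution. By Theorem~\ref{thm:C}(1), some $\Sym^a\cE\otimes A^{-b}$ is generated over a dense open set $U_0$. We may assume that $U_0$ embeds in $T$. A nonconstant map $C\to T$ that meets $U_0$ lifts to $U$ and extends to the smooth completion $\overline C$. Pulling back a suitable symmetric differential gives
\[
 b\deg(A|_{\overline C})\leq a\bigl(2g(\overline C)-2+\#(\overline C\setminus C)\bigr).
\]
By noetherian induction on $T$, the maps $C\to\mathcal H$ have bounded degree.

If there were infinitely many nonconstant ones, some smooth curve $C'$ would parametrize infinitely many of them through a morphism $C\times C'\to\mathcal H$. Suppose that this morphism is generically finite onto its image. Theorem~\ref{thm:C}(1) then makes the logarithmic cotangent bundle of $\overline C\times\overline{C'}$ ample with respect to a dense open set. This is impossible, since its restriction to a general $\overline C\times\{t\}$ has a trivial quotient. The image is therefore a curve. The normalization of its closure in $\mathcal H$ is hyperbolic, by the same theorem. By the theorem of de Franchis, it receives only finitely many nonconstant maps from $C$, a contradiction.
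\end{proof}

\end{document}
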